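# Learning and clustering arbitrary mixtures of product distributions in quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We learn every mixture of $k$ product distributions on $[q]^d$ to error $\varepsilon$ in time $(dq)^{O(\log(k/\varepsilon))}$. No separation or non-degeneracy is assumed, and the model may be misspecified. On the Boolean cube the best previous exponent was $O(k^2)$. For $\varepsilon\ge 1/\mathrm{poly}(k)$ our exponent matches the statistical query lower bound. For balanced mixtures with total coordinatewise squared Hellinger separation at least $C\log k$, we also cluster with the Bayes-optimal error, without a parametric model or an initialisation. This takes polynomial time at separation $k^{\Omega(1)}$. The results extend to unknown log-concave marginals. The main tool is a list-decoding algorithm for product distributions in the Hellinger geometry.

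## 1. Introduction

Dreveton, Gözeten, Grossglauser and Thiran [1] propose $\exp(-(1+o(1))\mathrm{Chernoff})$ as the universal benchmark for clustering error. Here $\mathrm{Chernoff}\gg\log k$ is the least Chernoff information between two of the $k$ components. They attain this rate for certain mixtures of product distributions in dimension $d$. Their guarantees require a known parametric family, sub-exponential tails, a good initial clustering, and $\mathrm{Chernoff}\gg d\sqrt k$.

Can one algorithm match the oracle classifier for arbitrary unknown product components, down to separation $\log k$? Can it still learn the mixture when there is no separation? We answer both questions.

### Previous results

The second question goes back to Kearns et al. [2].

- On $\{0,1\}^d$, Feldman, O'Donnell and Servedio [3] obtained running time $(d/\varepsilon)^{O(k^3)}$. They treated axis-aligned Gaussians for constant $k$ in [4].
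- Chen and Moitra [5] improved this to $k^{O(k^3)}(d/\varepsilon)^{O(k^2)}$, which to our knowledge is the best general bound. They reached exponent $O(\log k)$ in $d$ for mixtures of subcubes, and recorded the question of whether this is possible in general. They proved a statistical query (SQ) lower bound $d^{\Omega(\sqrt k)}$ for $\varepsilon\le k^{-\Omega(\sqrt k)}$. For constant or inverse-polynomial $\varepsilon$, the exponent was only known to lie between $\log k$ and $k^2$.
- Gordon et al. [6] identify the parameters in time exponential in $k$, given $2k-1$ coordinates that each separate all components.

Much faster algorithms are known for spherical Gaussians [7, 8, 9]. Moment methods cluster subgaussian mixtures in quasi-polynomial time when the means are separated in Euclidean distance [10, 11, 12, 13]. That distance does not measure statistical separation for general products. For example, $\mathrm{Ber}(d^{-1/2})^{\otimes d}$ and $\mathrm{Ber}(2d^{-1/2})^{\otimes d}$ have means at distance $1$, but Chernoff information of order $\sqrt d$. In a general mixture, no single rescaling suits all components.

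### Results

Let $q\ge2$. A *profile* is an array $p\in\mathbb R^{d\times q}$ whose rows $p_\ell$ are probability vectors, and $P_p$ is the corresponding product law on $[q]^d$. Write
$$H(P,Q)=\|\sqrt P-\sqrt Q\|_2,\qquad h(p,c)^2=\sum_{\ell=1}^d H(p_\ell,c_\ell)^2 .$$
Total variation distance is at most $H$. The function $h$ is a metric, and $h^2\le 2d$. Throughout, $0<\varepsilon\le1/2$, and running times also bound sample sizes.

**Theorem 1 (learning without separation).** Let $P$ be any distribution on $[q]^d$. Let $\mathrm{opt}$ be the minimum of $H(P,Q)$ over mixtures $Q$ of $k$ product distributions. Given $k$, $\varepsilon$ and i.i.d. samples from $P$, an algorithm running in time $(dq)^{O(\log(k/\varepsilon))}$ outputs a distribution $f$ such that, with probability at least $0.99$,
$$H(P,f)\le C\cdot\mathrm{opt}+\varepsilon .$$
Here $C$ is absolute. One can evaluate $f$ and sample from it within the same time bound.

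For a mixture with latent label $Z$, the *risk* of a classifier $\hat z$ is $\Pr(\hat z(X)\ne Z)$ on a fresh point, up to relabelling. The *Bayes risk* $\mathcal R^*$ is the least risk achievable when the mixture is known.

**Theorem 2 (Bayes-optimal clustering).** Let $P=\sum_{a=1}^k w_aP_{p_a}$, where $k\ge 2$ and all $w_a\ge\omega$. Let $t\ge1$ be an integer, and suppose that
$$\Delta:=\min_{a\ne b}h(p_a,p_b)^2\ \ge\ C\,t\,\omega^{-4/t}$$
for a large absolute constant $C$. Given $\omega,t,\varepsilon$, in time $(dq)^{O(t)}\mathrm{poly}(1/(\omega\varepsilon))$ and with probability at least $0.99$, one can:

1. estimate all weights and all entries of all profiles to within $\varepsilon$;
2. output a classifier of risk at most $\mathcal R^*+\varepsilon$;
3. if all entries of the profiles are at least a given $\eta>0$, output a classifier of risk at most $(1+\varepsilon)\mathcal R^*$, at the cost of a factor $\mathrm{poly}(1/\eta)$ in time.

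Since $\mathcal R^*\le (k-1)e^{-\mathrm{Chernoff}}$, part 3 attains the benchmark of [1]. It also attains the optimal leading constant, however small $\mathcal R^*$ is.

For $\omega\asymp1/k$, taking $t=\lceil\log k\rceil$ requires only $\Delta\ge C'\log k$. A constant $t$ gives polynomial time at any fixed polynomial separation $\Delta\ge C'k^{\gamma}$.

If the Hellinger affinities of individual coordinates are bounded away from zero, then $\Delta\asymp\mathrm{Chernoff}$. Indeed, Chernoff information is within a factor of two of $-\sum_\ell\log(1-H(p_{a\ell},p_{b\ell})^2/2)$. A hypothesis on Chernoff information alone cannot suffice, since for $d=1$ the components are not identifiable.

Both theorems rest on the following result, in which most of the data may be arbitrary.

**Theorem 3 (list decoding).** Let $0<\alpha,\delta\le1/2$, let $t\ge1$ be an integer, and put $B=t\alpha^{-4/t}$. There is an algorithm that draws $N=(dq)^{O(t)}\alpha^{-1}\log(1/\delta)$ samples from an arbitrary distribution $P$, runs in time $\mathrm{poly}(N)$, and outputs at most $2/\alpha$ profiles. For each fixed profile $p$ with
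$$\sum_x\min\{P(x),P_p(x)\}\ge2\alpha,$$
with probability at least $1-\delta$ some output $c$ satisfies $h(p,c)^2\le C_0B$. Here $C_0$ is absolute.

**Corollary 4.** Consider mixtures of $k$ product distributions whose marginals are unknown log-concave laws on $\mathbb R$ or $\mathbb Z$. With probability at least $0.9$, they can be learned to total variation error $\varepsilon$ in time $(dk/\varepsilon)^{O(\log(k/\varepsilon))}$. Under the weight and separation hypotheses of Theorem 2, risk $\mathcal R^*+\varepsilon$ is attained with the same probability in time $(d/(\omega\varepsilon))^{O(t)}$.

This covers axis-aligned Gaussian mixtures and the Laplace and Poisson mixtures of [1], with no bounds on locations or scales.

Section 7 shows that, at separation of order $tk^{1/t}$, SQ algorithms need exponent $\Omega(t)$ in $d$. So the exponent for parameter estimation in Theorem 2 matches the SQ lower bound up to a constant factor. So does the exponent in Theorem 1 when $\varepsilon\ge1/\mathrm{poly}(k)$.

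**Limitations.** The output of Theorem 1 need not be a mixture of products. For fixed $k$ and $\varepsilon\to0$, the bound of [5] can be smaller than ours. We do not address the regime of fewer samples than dimensions.

### Method and credits

The main difficulty is that the geometry around a component depends on its unknown variances. Suppose we know a profile $c$ with $h(p,c)^2\le R$. We express this knowledge by linear constraints on an *envelope* for the moments of $P_p$. We then use the envelope as the variance proxy in a semidefinite program. Rounding the program improves $R$ to $O(\sqrt{BR})$, and we iterate. Once $R$ is logarithmic, $\sqrt{P_p}$ nearly lies in an explicit space of quasi-polynomial dimension. Density estimation then becomes a convex likelihood problem.

Several ingredients have precedents:

- differences of pairs [14], norm minimisation to cover the inliers [15], repeated localisation [16] and list pruning [12], all from list-decodable learning;
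- robust Hellinger tests, due to Le Cam and Birgé (see [17] for the statistic used here);
- low-weight truncation of product vectors [18];
- positive semidefinite density models [19], and the robustness of maximum likelihood over convex classes [20];
- three-view spectral estimation [21].

## 2. Preliminaries

The notation $\lesssim$, $O$ and $\Omega$ hides absolute constants. Running times count real arithmetic operations. Operations on arrays are entrywise, with $0/0=0$.

We identify $x\in[q]^d$ with its one-hot profile, so that $\mathbb E_{P_p}x=p$. A *test* is an array $v\in[-1,1]^{d\times q}$. For profiles $p,c$ and any test $v$,
$$p\le 2c+2(\sqrt p-\sqrt c)^2,\qquad\text{so}\qquad \langle v^2,p\rangle\le2\langle v^2,c\rangle+2h(p,c)^2. \tag{1}$$
Cauchy–Schwarz gives
$$|\langle v,p-c\rangle|\le h(p,c)\sqrt{2\langle v^2,p+c\rangle}. \tag{2}$$
For the particular test $v=(p-c)/(p+c)$,
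$$\tau(p,c):=\langle v,p-c\rangle=\langle v^2,p+c\rangle\in\big[h(p,c)^2,\ 2h(p,c)^2\big]. \tag{3}$$
These facts also apply to distributions and $H$, by viewing a distribution as a profile with one row.

For $x\sim P_p$, Bernstein's inequality gives
$$\Pr(|\langle v,x-p\rangle|\ge s)\le2e^{-\Omega(\min\{s^2/\langle v^2,p\rangle,\ s\})},\qquad 
\|\langle v,x-p\rangle\|_{2t}\lesssim\sqrt{t(t+\langle v^2,p\rangle)}. \tag{4}$$

For distinct profiles $c,c'$, put $v=(c-c')/(c+c')$. Say that $x$ *prefers $c$ to $c'$* if $\langle v,x-(c+c')/2\rangle>0$. No point prefers each of two profiles to the other.

**Lemma 5.** Let $v$ be as above and $\tau=\tau(c,c')$. If $h(p,c)\le h(c,c')/8$, then $\langle v^2,p\rangle\le3\tau$, and every $x$ that does not prefer $c$ to $c'$ satisfies $|\langle v,x-p\rangle|\ge\tau/7$. In particular, such points have $P_p$-probability at most $2e^{-\Omega(\tau)}$.

*Proof.* We have $h(p,c)^2\le\tau/64$ and $\langle v^2,c\rangle\le\tau$. So (1) gives the first claim, and (2) gives $|\langle v,p-c\rangle|\le\tau/\sqrt8$. Hence
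$$\langle v,p-(c+c')/2\rangle\ge\tau/2-\tau/\sqrt8\ge\tau/7 .$$
The last claim follows from (4). ∎

Let $e_j$ denote the $j$-th elementary symmetric polynomial.

**Lemma 6.**

(i) If $a\in[0,1]^d$, then $\sum_\ell a_\ell\le t+(t!\,e_t(a))^{1/t}$.

(ii) If $b\in[-2,2]^d$ and $V=\sum_\ell b_\ell^2$, then
$$\Big|\sum_\ell b_\ell\Big|\le8t+\sqrt{8tV}+2\,(t!\,|e_t(b)|)^{1/t}.$$

*Proof.* (i) We may assume $U=\sum a_\ell\ge t$. Summing successively over $t$ distinct indices gives $t!\,e_t(a)\ge(U-t)^t$.

(ii) By symmetry we may assume $S=\sum b_\ell>\max\{8t,\sqrt{8tV}\}$. We show by induction that $je_j\ge(S/2)e_{j-1}>0$ for $1\le j\le t$. Newton's identity is
$$je_j=\sum_{i=1}^j(-1)^{i-1}e_{j-i}\sum_\ell b_\ell^i .$$
For $i\ge2$ we have $|\sum_\ell b_\ell^i|\le2^{i-2}V$. By induction, $0<e_{j-i}\le(2t/S)^{i-1}e_{j-1}$. Therefore
$$je_j\ge e_{j-1}\Big(S-\frac{2tV}{S}\sum_{m\ge0}(4t/S)^m\Big)\ge \frac S2\,e_{j-1}.$$
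Thus $t!\,e_t\ge(S/2)^t$. ∎

## 3. List decoding: proof of Theorem 3

If $2d\le C_0B$, any profile is a valid output. So assume $2d>C_0B$, which implies $d\ge t$. Fix $p$ as in the theorem, and let $x_1,\dots,x_N$ be the samples.

### 3.1 The inliers

For the analysis only, mark each sample $x$ independently with probability $\min\{1,P_p(x)/P(x)\}$. Let $I$ be the set of marked indices. Conditionally on $I$, the marked samples are i.i.d. from a law $P^\circ\le P_p/\alpha$.

For $N$ as in the theorem, with probability at least $1-\delta$ we have $|I|\ge\alpha N$, and each of the following averages is within $(dq)^{-2t}$ of its expectation under $P^\circ$ or $P^\circ\otimes P^\circ$:

- the average over $I$ of any product of $t$ entries of $x$;
- the average over $I$ of any product of $2t$ entries of $x-p$;
- the average over $I\times I$ of any product of $2t$ entries of $x-y$.

Indeed, there are at most $3(dq)^{2t}$ such functions, each bounded by $1$. The diagonal of $I\times I$ contributes bias at most $2/|I|$. So the Chernoff and bounded differences inequalities apply.

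We condition on this event. The rest of the proof is deterministic. Expanding the power and using (4), we get, simultaneously for all tests $v$,
$$\Big(\frac1{|I|}\sum_{i\in I}\langle v,x_i-p\rangle^{2t}\Big)^{1/(2t)}\lesssim\alpha^{-1/(2t)}\sqrt{t(t+\langle v^2,p\rangle)}. \tag{5}$$

### 3.2 The program

For $z\in\mathbb R^{d\times q}$, let $z^{[t]}$ be the vector with entries
$$z^{[t]}_{J,s}=\prod_{\ell\in J}z_{\ell,s_\ell},\qquad J\subseteq[d],\quad |J|=t,\quad s\in[q]^J .$$
Its dimension is at most $(dq)^t/t!$, and
$$\langle v^{[t]},z^{[t]}\rangle=e_t\big(\langle v_1,z_1\rangle,\dots,\langle v_d,z_d\rangle\big).$$

Fix a profile $c$ and a number $R\ge B$; note that $B\ge t$. A *$(c,R)$-envelope* is a vector of the form
$$\Gamma_{J,s}=(dq)^{-t}+\sum_{T\subseteq J}G_T(s_T)\prod_{\ell\in J\setminus T}2c_{\ell,s_\ell},$$
where the arrays $G_T:[q]^T\to[0,\infty)$ satisfy
$$\sum_{|T|=j}\|G_T\|_1\le\frac{(2R)^j}{j!}\qquad(0\le j\le t).$$
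For a test $v$, put $\Lambda=3R+2\langle v^2,c\rangle$. Bounding $v^2$ by $1$ on the coordinates in $T$ gives
$$t!\,\langle(v^2)^{[t]},\Gamma\rangle\le1+\sum_{j=0}^t\binom tj(2R)^j(2\langle v^2,c\rangle)^{t-j}\le\Lambda^t. \tag{6}$$

The variables of the program $\mathcal P(c,R)$ are a $(c,R)$-envelope $\Gamma$, given through the $G_T$, and a symmetric probability distribution $W$ on $[N]^2$. Put $W_i=\sum_jW_{ij}$, and write $(x,y)=(x_i,x_j)$ for $(i,j)\sim W$. The program minimises $\sum_iW_i^2$ subject to

(a) $W_{ij}\le W_i/(\alpha N)$ for all $i,j$;

(b) $\mathbb E_W\,x^{[t]}\le\alpha^{-1}\Gamma$ entrywise;

(c) $\mathbb E_W\,(x-y)^{[t]}\big((x-y)^{[t]}\big)^{\top}\preceq2^t\alpha^{-2}\operatorname{diag}\Gamma$.

This is a convex program with linear and semidefinite constraints, of size $\mathrm{poly}(N)$.

**Lemma 7.** If $h(p,c)^2\le R$, then the uniform distribution $W^*$ on $I\times I$ is feasible with some envelope.

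*Proof.* Put $g=2(\sqrt p-\sqrt c)^2$, so that $\|g\|_1\le2R$. The arrays $G_T=\bigotimes_{\ell\in T}g_\ell$ define an envelope. By (1), it satisfies $\Gamma\ge p^{[t]}+(dq)^{-t}$. Constraints (a) and (b) follow from Section 3.1.

For (c), first take $x,y$ independent with law $P_p$. The rows of $x-y$ are independent and centred. So the second moment matrix of $(x-y)^{[t]}$ is block diagonal, with blocks
$$\bigotimes_{\ell\in J}2(\operatorname{diag}p_\ell-p_\ell p_\ell^\top).$$
It is therefore at most $2^t\operatorname{diag}p^{[t]}$. Passing to $P^\circ\otimes P^\circ$ costs a factor of at most $\alpha^{-2}$. Passing to $I\times I$ adds an error of operator norm at most $(dq)^t(dq)^{-2t}=(dq)^{-t}$. ∎

**Lemma 8.** Every feasible $W$ satisfies, for all tests $v$,
$$\|\langle v,x-y\rangle\|_{L^{2t}(W)}\lesssim\alpha^{-1/t}\sqrt{t(R+\langle v^2,c\rangle)}.$$

*Proof.* By Lemma 6(i), (b) and (6),
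$$\|\langle v^2,x\rangle\|_t\le t+\alpha^{-1/t}\Lambda\le2\alpha^{-1/t}\Lambda .$$
Put $b_\ell=\langle v_\ell,x_\ell-y_\ell\rangle\in[-2,2]$ and $V=\sum b_\ell^2$. Then $V\le2\langle v^2,x\rangle+2\langle v^2,y\rangle$. Since $W$ is symmetric, $\|V\|_t\le8\alpha^{-1/t}\Lambda$.

Evaluating (c) at the vector $v^{[t]}$ and using (6) gives
$$\mathbb E_W\,(t!\,e_t(b))^2\le t!\,2^t\alpha^{-2}\Lambda^t\le\alpha^{-2}(2t\Lambda)^t .$$
So each of the three terms in Lemma 6(ii) has $L^{2t}$ norm $O(\alpha^{-1/t}\sqrt{t\Lambda})$. ∎

### 3.3 Rounding

Let $W$ be optimal. For each $i$ with $W_i>0$, define
$$K_{ij}=W_{ij}/W_i,\qquad m_i=\sum_jK_{ij}x_j .$$
Each $m_i$ is a profile. Put $r=C_1(BR)^{1/4}$, where $C_1$ is a sufficiently large absolute constant.

**Lemma 9.** If $h(p,c)^2\le R$, then the indices $i$ with $h(m_i,p)\le r$ have total weight $\sum W_i\ge\alpha/2$.

*Proof.* Let $\beta=\sum_{i\in I}W_i$. Optimality along the segment towards $W^*$ gives $\sum_iW_i(W_i^*-W_i)\ge0$. Hence $\beta/|I|\ge\sum_iW_i^2\ge1/N$, so
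$$\beta\ge|I|/N\ge\alpha. \tag{7}$$
Summing (a) over $i$ and using symmetry gives $W_j\le1/(\alpha N)$ for all $j$.

Let $W'$ be $W$ conditioned on $i\in I$. Then $W'\le W/\alpha$, and the first marginal of $W'$ is at most $1/(\alpha|I|)$ at every point. Let $\nu$ be its second marginal.

Write $y-p=(y-x)+(x-p)$, and apply Lemma 8 and (5) under $W'$. By (1), $\langle v^2,c\rangle\le2\langle v^2,p\rangle+2R$. We obtain, for all tests $v$,
$$\|\langle v,y-p\rangle\|_{L^{2t}(\nu)}\lesssim\alpha^{-3/(2t)}\sqrt{t(R+\langle v^2,p\rangle)}. \tag{8}$$

For $i\in I$ with $W_i>0$, put $\chi_i=\sum_jK_{ij}^2/\nu_j$. By (a),
$$\sum_iW_i'\chi_i\le\frac1{\alpha N}\sum_{j:\nu_j>0}\frac{\sum_iW'_iK_{ij}}{\nu_j}\le\frac1\alpha .$$
So the indices with $\chi_i\le2/\alpha$ have $W'$-weight at least $1/2$, and hence $W$-weight at least $\alpha/2$.

Fix such an index. For every test $v$, Jensen's inequality and Cauchy–Schwarz give
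$$|\langle v,m_i-p\rangle|^t\le\sum_jK_{ij}|\langle v,x_j-p\rangle|^t\le\sqrt{\chi_i}\;\|\langle v,y-p\rangle\|^t_{L^{2t}(\nu)} .$$
With (8), this yields
$$|\langle v,m_i-p\rangle|\lesssim\sqrt{B(R+\langle v^2,p\rangle)}.$$
Take $v=(m_i-p)/(m_i+p)$ and $\tau=\tau(m_i,p)$. By (3), $\tau^2\lesssim B(R+\tau)$. Since $B\le R$, it follows that $h(m_i,p)^2\le\tau\lesssim\sqrt{BR}$. ∎

### 3.4 Halving the squared radius

Suppose $R>C_0B$, and we have a list of at most $2/\alpha$ profiles, one of which satisfies $h(p,c)^2\le R$. We construct such a list for $R/2$.

**Step 1: candidates.** For each $c$ in the list, solve $\mathcal P(c,R)$, skipping infeasible programs. Call $m_i$ *heavy* if the indices $j$ with $h(m_i,m_j)\le2r$ have weight at least $\alpha/2$. Keep a maximal set of heavy profiles at pairwise distances greater than $4r$. Their balls of radius $2r$ are disjoint, so there are at most $2/\alpha$ of them.

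Let $\mathcal M$ be the union of these sets over $c$. Then $|\mathcal M|\le4/\alpha^2$. The profiles supplied by Lemma 9 are heavy, so some $c^*\in\mathcal M$ has $h(c^*,p)\le5r$.

**Step 2: pruning.** Say that a sample *supports* $c\in\mathcal M$ if it prefers $c$ to every $c'\in\mathcal M$ with $h(c,c')\ge40r$. Among the candidates with at least $\alpha N/2$ supporters, keep a maximal set at pairwise distances at least $40r$. This is the new list. Its members have disjoint sets of supporters, so it has size at most $2/\alpha$.

We check that $c^*$ has enough supporters. Let $h(c^*,c')\ge40r$ and $\tau=\tau(c^*,c')$. Then $\tau\ge C_1^2B\ge t$. By Lemma 5, (5) and Markov's inequality, the fraction of $I$ that does not prefer $c^*$ to $c'$ is at most
$$\alpha^{-1}\big(O(t/\tau)\big)^t\le\alpha^3\big(O(C_1^{-2})\big)^t\le\alpha^2/8 .$$
A union bound over $c'$ shows that at least half of $I$ supports $c^*$.

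The new list therefore contains a profile within $45r$ of $p$. If $C_0$ is large enough in terms of $C_1$, then
$$(45r)^2=2025\,C_1^2\sqrt{BR}\le R/2 .$$

Start with any single profile and $R=2d$, and repeat until $R\le C_0B$. This takes $O(\log d)$ rounds and proves Theorem 3. ∎

*Remark on precision.* We have treated the programs as solved exactly, but approximate solutions suffice. Suppose $W$ satisfies the linear constraints, violates (c) by at most $\xi$ in operator norm, and has objective value at most the optimum plus $\xi$. Take $\xi\le\alpha(dq)^{-t}/(8N)$. Since $W^*$ satisfies (c) with margin $(dq)^{-t}$, the point $(1-\alpha/4)W+(\alpha/4)W^*$ is feasible. Comparing objective values gives $\beta\ge|I|/(2N)$ in place of (7). Only absolute constants change.

## 4. Density estimation: proof of Theorem 1

Let $\gamma$ be a sufficiently small constant multiple of $\varepsilon^2$. Run Theorem 3 with
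$$\alpha=\gamma/k,\qquad t=\lceil\log(1/\alpha)\rceil,\qquad\delta=1/(200k).$$
Call the resulting list $\mathcal L$, adding an arbitrary profile if it is empty. Put $R=C_0B$ and $D=\lceil e^2R+\log(1/\gamma)\rceil$. Both are $O(\log(k/\varepsilon))$.

### 4.1 A convex class of distributions

For $c\in\mathcal L$ and each $\ell$, extend $u_{\ell,0}=\sqrt{c_\ell}$ to an orthonormal basis $u_{\ell,0},\dots,u_{\ell,q-1}$ of $\mathbb R^q$. The functions
$$u_\kappa(x)=\prod_\ell u_{\ell,\kappa_\ell}(x_\ell),\qquad\kappa\in\{0,\dots,q-1\}^d,$$
form an orthonormal basis of $\ell^2([q]^d)$. Let $\phi_c(x)$ be the vector of those $u_\kappa(x)$ for which $\kappa$ has fewer than $D$ nonzero entries.

Concatenate the vectors $\phi_c(x)$ into $\phi(x)\in\mathbb R^M$, where $M\le(2/\alpha)(dq)^D$. Let $\mathcal S$ be the set of positive semidefinite matrices of trace one that are block diagonal, with one block for each $c$. Define
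$$f_\rho(x)=\phi(x)^\top\rho\,\phi(x),\qquad\mathcal F=\{f_\rho:\rho\in\mathcal S\}.$$
By orthonormality, $\mathcal F$ is a convex class of probability distributions.

Summing $u_\kappa u_{\kappa'}$ over the last $d-j$ coordinates gives zero unless $\kappa$ and $\kappa'$ agree there. If they agree, it gives the product over the first $j$ coordinates. So all prefix marginals of $f_\rho$ are computable in time $\mathrm{poly}(M,d)$, and we can sample one coordinate at a time.

**Lemma 10.** If $c\in\mathcal L$ and $h(p,c)^2\le R$, then some $g\in\mathcal F$ has $H(g,P_p)^2\le2\gamma$.

*Proof.* We have $\sqrt{P_p}=\bigotimes_\ell\sqrt{p_\ell}$. So its squared coefficients in the basis $(u_\kappa)$ form a product distribution on $\kappa$, under which
$$\Pr(\kappa_\ell\ne0)=1-\langle\sqrt{p_\ell},\sqrt{c_\ell}\rangle^2\le H(p_\ell,c_\ell)^2 .$$
The probability of at least $D$ nonzero entries is at most $R^D/D!\le(eR/D)^D\le\gamma$.

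Let $\psi$ be the normalised projection of $\sqrt{P_p}$ onto the span of the entries of $\phi_c$. Then $\psi^2\in\mathcal F$, and
$$H(\psi^2,P_p)^2\le\|\psi-\sqrt{P_p}\|_2^2\le2-2\sqrt{1-\gamma}\le2\gamma .\qquad∎$$

**Lemma 11.** With probability at least $0.995$, some $g\in\mathcal F$ has $H(P,g)\lesssim\mathrm{opt}+\sqrt\gamma$.

*Proof.* Let $Q=\sum_aw_aQ_a$ attain $\mathrm{opt}$. Call $a$ *bad* if $\sum_x\min\{P(x),Q_a(x)\}<2\alpha$, and let $w_{\rm bad}$ be the total weight of the bad components.

For bad $a$, the set $E_a=\{Q_a>P\}$ satisfies $P(E_a)+Q_a(E_a^c)<2\alpha$. The union $E$ of these sets therefore has $P(E)\le2\gamma$ and $Q(E)\ge w_{\rm bad}/2$. By (1), $Q(E)\le2P(E)+2\,\mathrm{opt}^2$. Hence $w_{\rm bad}\le8\gamma+4\,\mathrm{opt}^2$.

With probability at least $0.995$, Theorem 3 succeeds for every other component. Replace each such component by its approximation from Lemma 10, and each bad component by any member of $\mathcal F$. This gives $g\in\mathcal F$. Joint convexity of $H^2$ gives $H(g,Q)^2\le2\gamma+2w_{\rm bad}$, and the triangle inequality finishes the proof. ∎

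### 4.2 Maximum likelihood

Draw $n=CM^2/\gamma^2$ fresh samples, and put
$$L(\rho)=\frac1n\sum_{i:\ \phi(x_i)\ne0}\log f_\rho(x_i).$$
The function $\rho\mapsto L((1-\gamma)\rho+\gamma\,\mathrm{Id}/M)$ is concave on $\mathcal S$ and is at least $L(\rho)-2\gamma$. Its gradient has Frobenius norm at most $M/\gamma$. So projected gradient ascent finds, in time $\mathrm{poly}(M,n,d)$, a matrix $\hat\rho\in\mathcal S$ with $L(\hat\rho)\ge\max_{\mathcal S}L-3\gamma$. We output $f=f_{\hat\rho}$.

Take $g$ from Lemma 11 and put $v=(g-f)/(g+f)$. Where $\phi=0$ we have $v=0$. At the other sample points $f>0$, and the inequality $\log z\ge1-1/z$ gives $v\le\log\frac{g+f}{2f}$. Since $(g+f)/2\in\mathcal F$,
$$\frac1n\sum_iv(x_i)\le3\gamma .$$

For $0\le s<1$ we have $\{v>s\}=\{(1-s)g-(1+s)f>0\}$, and similarly for $\{v<-s\}$. These are positivity sets of functions in the span of the products of two entries of $\phi$. That span does not depend on the fresh samples, and its positivity sets have VC dimension at most $M^2$.

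By the VC inequality, with probability at least $0.995$ all these sets have empirical frequency within $\gamma$ of their probability. Integrating over $s$ gives $\langle v,P\rangle\le5\gamma$.

Put $\tau=\tau(g,f)$ and $\theta=H(P,g)$. Since $\langle v,g+f\rangle=0$, we have $\langle v,g\rangle=\tau/2$. By (1) and (3), $\langle v^2,P+g\rangle\le3\tau+2\theta^2$. So (2) gives
$$\frac\tau2\le5\gamma+\theta\sqrt{6\tau+4\theta^2}\le5\gamma+\frac\tau4+8\theta^2 .$$
Thus $H(g,f)^2\le\tau\le20\gamma+32\theta^2$, and $H(P,f)\lesssim\mathrm{opt}+\sqrt\gamma$.

Since $dq\ge2$, factors polynomial in $k/\varepsilon$ are absorbed in $(dq)^{O(\log(k/\varepsilon))}$. This proves Theorem 1. ∎

## 5. Clustering: proof of Theorem 2

Each step uses fresh samples and is run with a small constant failure probability.

**Step 1: one centre per component.** Apply Theorem 3 with $\alpha=\omega/2$ and $\delta=1/(1000k)$. Put $r^2=C_2B$ for a large constant $C_2\ge C_0$. The list has at most $4/\omega$ members, and for each $a$ it contains some $c_a$ with $h(c_a,p_a)\le r$. We have
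$$4\log(2/\omega)\le B\le16t\omega^{-4/t}.$$
So we may assume $\sqrt\Delta\ge1000r$. Also, by the choice of $C_2$, the terms $e^{-\Omega(r^2)}$ below are smaller than any required fixed power of $\omega/2$. Recall that $k\le1/\omega$.

Now say that $x$ *supports* a member $c$ of the list if it prefers $c$ to every member at distance at least $8r$. By Lemma 5, a point from $P_{p_a}$ supports $c_a$ except with probability $(8/\omega)e^{-\Omega(r^2)}\le\omega/8$. A point that supports $c_a$ supports no member at distance at least $8r$ from $c_a$.

Under $P$, each $c_a$ is therefore supported with probability at least $7\omega/8$. A member farther than $9r$ from every $p_a$ is supported with probability at most $\omega/8$.

Using $\mathrm{poly}(1/\omega)$ samples, keep the members with empirical support at least $\omega/2$. Then take a maximal subset at pairwise distances greater than $18r$. This leaves exactly one centre per component. Call it $c_a$ again; it satisfies $h(c_a,p_a)\le9r$.

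**Step 2: three conditionally independent labels.** Assign the coordinates independently and uniformly to three blocks. Each coordinate contributes at most $2$ to $h(c_a,c_b)^2$, which is at least $(982r)^2$. By a Chernoff bound, with probability at least $1-3k^2e^{-\Omega(r^2)}$, every block receives at least one sixth of every such sum.

Within each block, the centres are then at least $400r$ apart, and $c_a$ is still within $9r$ of $p_a$. Let $Y_j$ be the index of the centre that $x$ prefers to all others when only block $j$ is used. If there is none, let $Y_j=1$. By Lemma 5,
$$\Pr(Y_j\ne a\mid Z=a)\le2ke^{-\Omega(r^2)}\le1/100 .$$
The labels $Y_1,Y_2,Y_3$ are independent given $Z$.

**Step 3: removing the label noise.** Let $A_j(b,a)=\Pr(Y_j=b\mid Z=a)$. In the $\ell^1$ operator norm, $\|A_j-\mathrm{Id}\|\le1/50$, and so $\|A_j^{-1}-\mathrm{Id}\|\le1/49$.

Let $F$ be the matrix of joint probabilities of $(Y_1,Y_2)$. Let $F_a(b,b')=\Pr(Y_1=b,Y_2=b',Y_3=a)$. Conditional independence gives
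$$F=A_1\operatorname{diag}(w)A_2^\top,\qquad S_a:=F_aF^{-1}=A_1\operatorname{diag}\big(A_3(a,\cdot)\big)A_1^{-1}.$$
Since $\|F^{-1}\|\le2k/\omega$, empirical frequencies estimate every $S_a$ to accuracy $\zeta$ from $\mathrm{poly}(1/(\omega\zeta))$ samples.

The eigenvalue $A_3(a,a)$ is at least $0.99$, and the others lie in $[0,0.01]$. Also $(A_1^{-1})_{aa}\ge48/49$. Hence column $a$ of $S_a^m$, divided by the sum of its entries, equals column $a$ of $A_1$ up to $\ell^1$ error $O(99^{-m})$.

An error $\zeta\le1$ in $S_a$ changes $S_a^m$ by at most $m3^m\zeta$, and the normalising sum is $\Omega(0.99^m)$. Taking $m=O(\log(1/\xi))$ and $\zeta=\xi^{O(1)}$ therefore estimates $A_1$ to any accuracy $\xi$. By symmetry, the same holds for $A_2$ and $A_3$.

The law of $Y_1$ is $A_1w$. For a coordinate $\ell$ outside block $j$ and a symbol $s$,
$$\big(\Pr(Y_j=b,\ X_\ell=s)\big)_b=A_j\,\big(w_a\,p_{a\ell}(s)\big)_a .$$
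Solve these well-conditioned systems using empirical frequencies, divide by the estimated weights, and project onto the probability simplices. This estimates all parameters to any accuracy $\xi$ at cost $\mathrm{poly}(dq/(\omega\xi))$, which proves part 1.

**Step 4: classification.** Put $\mu_a=w_aP_{p_a}$, let $\hat\mu_a$ be its plug-in estimate, and set $\hat z(x)=\arg\max_a\hat\mu_a(x)$. The excess risk is at most
$$\sum_a\|\hat\mu_a-\mu_a\|_1\le(k+dq)\xi,$$
which gives part 2.

For part 3, take $\xi=\varepsilon\min\{\eta,\omega\}/(Cd)$. Then $e^{-\varepsilon/4}\le\hat\mu_a/\mu_a\le e^{\varepsilon/4}$ everywhere. If $z^*$ is the Bayes rule, then at every $x$,
$$\sum_{a\ne\hat z}\mu_a\le e^{\varepsilon/4}\sum_{a\ne\hat z}\hat\mu_a\le e^{\varepsilon/4}\sum_{a\ne z^*}\hat\mu_a\le e^{\varepsilon/2}\sum_{a\ne z^*}\mu_a .$$
Sum over $x$ and use $e^{\varepsilon/2}\le1+\varepsilon$. ∎

## 6. Log-concave marginals: proof of Corollary 4

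A log-concave density or mass function with standard deviation $\sigma$ is unimodal and bounded by $O(1/\sigma)$. By Chebyshev's inequality, it has mass at most $\eta$ farther than $\sigma/\sqrt\eta$ from its mean. Average it over intervals of length about $\eta\sigma$ inside this range, using single integers in the discrete case if $\eta\sigma<1$. This shows that it is within $L^1$ distance $O(\eta)$ of a step function with $s=O(\eta^{-3/2})$ jumps.

Draw $O(\zeta^{-1}\log(d/\zeta))$ samples. Partition each axis into *cells*: the observed values, and the gaps they leave. With probability at least $0.99$, every gap has mass at most $\zeta$ under the corresponding marginal of $P$.

Fix a reference law on each cell of positive Lebesgue or counting measure, uniform if the cell is bounded. Let $\bar p_{a\ell}$ give each cell the same mass as $p_{a\ell}$, spread according to the reference law.

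Averaging is an $L^1$ contraction, so the bounded cells on which the step function is constant contribute $O(\eta)$ to $\|p_{a\ell}-\bar p_{a\ell}\|_1$. There are at most $s+2$ other gaps. Each contributes at most twice its $p_{a\ell}$-mass, hence at most $2\zeta/w_a$. Therefore
$$\sum_aw_a\sum_\ell\|p_{a\ell}-\bar p_{a\ell}\|_1\lesssim d(\eta+ks\zeta). \tag{9}$$

With $q=\mathrm{poly}(dk/\varepsilon)$ cells per axis, we can make (9) at most $\varepsilon/2$. The cell indices of a sample follow a mixture of $k$ products on $[q]^d$. Learn that mixture to error $\varepsilon/2$ by Theorem 1, and spread its mass using the reference laws. This proves the first claim.

For clustering, make (9) at most $\varepsilon\omega/2$, which needs $q=\mathrm{poly}(d/(\omega\varepsilon))$. Since $H^2\le\|\cdot\|_1$, each component moves by at most $1$ in the metric $h$. The Bayes risk changes by at most $\varepsilon/2$. The mixture with marginals $\bar p_{a\ell}$ has the same separation and Bayes risk as the mixture of cell indices. So Theorem 2 applies to the cell indices, after enlarging $C$. ∎

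## 7. The matching lower bound

We adapt the standard parity argument [22]. Codes were recently used for low-degree lower bounds on clustering in [23]. A statistical query of tolerance $\theta$ returns the mean of a chosen $[-1,1]$-valued function to within $\theta$.

**Proposition 12.** Let $k$ be a power of two and $1\le t\le c_0\log k$, where $c_0$ is a small absolute constant. Put $L=\lfloor(t/e)(k/4)^{1/t}\rfloor$ and let $d\ge2L^2$. Consider equal-weight mixtures of $k$ products on $\{0,1\}^d$ with $\Delta\ge L/2$. Learning these to total variation error $1/4$, with probability $2/3$, requires at least
$$\theta^2\,2^{-L-1}\big(d/(2L)\big)^{t+1}$$
statistical queries of tolerance $\theta$.

For $t=\lfloor c_0\log k\rfloor$ we have $L=O(\log k)$. So for large $k$, either the number of queries or the inverse tolerance is $d^{\Omega(\log k)}$.

*Proof.* For small $c_0$ we have $L\ge8\log(4k)>t$. Choose a uniformly random binary generator matrix with $\log_2k$ rows and $L$ columns. Some nonempty set of at most $t$ columns sums to zero with probability at most $(eL/t)^t/k\le1/4$. Some nonzero message has a codeword of weight below $L/4$ with probability at most $ke^{-L/8}\le1/4$. Hence there is a linear code with $k$ words, distance at least $L/4$, and dual distance greater than $t$.

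Choose a prime $\pi\in[d/(2L),d/L]$, so that $\pi\ge L$. Index $L\pi$ of the coordinates by $[L]\times\mathbb F_\pi$. For each polynomial $g$ of degree at most $t$ over $\mathbb F_\pi$, define $Q_g$ by placing a uniform codeword on the coordinates $(i,g(i))$, with independent fair bits elsewhere. This is an equal-weight mixture of $k$ products with $\Delta\ge L/2$.

Let $\varphi_g$ be the density of $Q_g$ relative to the uniform law. Then $\varphi_g-1$ is the sum of the characters of the nonzero dual codewords, and $\|\varphi_g-1\|_2^2\le2^L$. Two placements share at most $t$ coordinates, so the functions $\varphi_g-1$ are pairwise orthogonal.

In particular, $Q_g(\operatorname{supp}Q_{g'})=k/2^L<1/2$ for $g\ne g'$. So any output is within $1/4$ of at most one $Q_g$.

Answer each query by its mean under the uniform law whenever that answer is valid. By Bessel's inequality, it is invalid for at most $2^L/\theta^2$ polynomials. For uniformly random $g$, an algorithm making $n$ queries therefore succeeds with probability at most $(1+n2^L/\theta^2)/\pi^{t+1}$. The bound follows. ∎

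## References

1. M. Dreveton, A. Gözeten, M. Grossglauser, P. Thiran. Universal lower bounds and optimal rates: achieving minimax clustering error in sub-exponential mixture models. COLT 2024.
2. M. Kearns, Y. Mansour, D. Ron, R. Rubinfeld, R. Schapire, L. Sellie. On the learnability of discrete distributions. STOC 1994.
3. J. Feldman, R. O'Donnell, R. Servedio. Learning mixtures of product distributions over discrete domains. SIAM J. Comput. 37, 2008.
4. J. Feldman, R. Servedio, R. O'Donnell. PAC learning axis-aligned mixtures of Gaussians with no separation assumption. COLT 2006.
5. S. Chen, A. Moitra. Beyond the low-degree algorithm: mixtures of subcubes and their applications. STOC 2019.
6. S. Gordon, E. Jahn, B. Mazaheri, Y. Rabani, L. Schulman. Identification of mixtures of discrete product distributions in near-optimal sample and time complexity. arXiv:2309.13993.
7. I. Diakonikolas, D. Kane. Small covers for near-zero sets of polynomials and learning latent variable models. FOCS 2020.
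8. A. Liu, J. Li. Clustering mixtures with almost optimal separation in polynomial time. STOC 2022.
9. I. Diakonikolas, D. Kane. Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669.
10. S. Hopkins, J. Li. Mixture models, robustness, and sum of squares proofs. STOC 2018.
11. P. Kothari, J. Steinhardt, D. Steurer. Robust moment estimation and improved clustering via sum of squares. STOC 2018.
12. I. Diakonikolas, D. Kane, A. Stewart. List-decodable robust mean estimation and learning mixtures of spherical Gaussians. STOC 2018.
13. I. Diakonikolas, S. Hopkins, A. Pensia, S. Tiegel. SoS certifiability of subgaussian distributions and its algorithmic applications. arXiv:2410.21194.
14. I. Diakonikolas, D. Kane, S. Karmalkar, A. Pensia, T. Pittas. List-decodable sparse mean estimation via difference-of-pairs filtering. NeurIPS 2022.
15. S. Karmalkar, A. Klivans, P. Kothari. List-decodable linear regression. NeurIPS 2019.
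16. M. Charikar, J. Steinhardt, G. Valiant. Learning from untrusted data. STOC 2017.
17. A. T. Suresh. Robust hypothesis testing and distribution estimation in Hellinger distance. AISTATS 2021.
18. A. Bakshi, J. Bostanci, W. Kretschmer, Z. Landau, J. Li, A. Liu, R. O'Donnell, E. Tang. Learning the closest product state. STOC 2025.
19. A. Rudi, C. Ciliberto. PSD representations for effective probability models. NeurIPS 2021.
20. Y. Baraud, L. Birgé. Rho-estimators revisited: general theory and applications. Ann. Statist. 46, 2018.
21. E. Mossel, S. Roch. Learning nonsingular phylogenies and hidden Markov models. Ann. Appl. Probab. 16, 2006.
22. A. Blum, M. Furst, J. Jackson, M. Kearns, Y. Mansour, S. Rudich. Weakly learning DNF and characterizing statistical query learning using Fourier analysis. STOC 1994.
23. A. Carpentier, N. Verzelen. Low-degree polynomials lower bounds for clustering in small dimension. arXiv:2610.37272.
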